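\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}

\begin{document}

\title{Algebraic flatness of Hecke algebras of nonpositively curved orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The aim of this paper is to extend the flatness theorem for deformed Coxeter group algebras to Hecke algebras of nonpositively curved orbifolds. Let $W$ be a Coxeter group with Coxeter matrix $M=(m_{ij})$ and even subgroup $W_+$. Etingof and Rains \cite{ER1} deformed the group algebra of $W_+$ to an algebra $A_+(M)$, replacing each relation $(s_is_j)^{m_{ij}}=1$ by $\prod_l(s_is_j-t_{ijl})=0$. Their main theorem says that $A_+(M)$ is flat exactly when $W$ has no finite parabolic subgroup of rank 3. In that case reduced words give a basis over the ring of Laurent polynomials in the $t_{ijl}$. In the sequel \cite{ER2} they found, for every $M$, the locus of parameters at which reduced words give a basis.

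A similar deformation exists when a group $G$ acts on a simply connected space $X$. One takes the group algebra of $\pi_1(X^\circ/G)$, where $X^\circ$ is the set of points with trivial stabilizer, and imposes a polynomial relation of degree $m$ on each loop around a rotation locus of order $m$. This is the Hecke algebra $H$ of the orbifold $X/G$. For complex orbifolds it was introduced in \cite{E}, where it is shown to be \emph{formally} flat if $\pi_2(X)\otimes\mathbb Q=0$. To pass from formal to algebraic flatness one needs a spanning set indexed by $G$. In \cite{ER1} this set comes from the combinatorics of reduced words, which is not available for other groups.

We show that geodesics provide such a set. Let $X$ be a CAT(0) space on which $G$ acts properly and locally linearly (Definition \ref{ll}). For example, $X$ may be a Hadamard manifold with an orientation preserving action, or the Davis complex of $W$ with $G\subset W_+$. We prove that, over any commutative ring and for all parameters, the geodesics from a base point to the points of its orbit span $H$ (Theorem \ref{span}). Our main result (Theorem \ref{main}) is that they form a basis if and only if the local Hecke algebras at the points of codimension 3 are flat. In particular, the generic Hecke algebra is free over the Laurent polynomial ring if and only if there are no points of codimension 3 (Corollary \ref{generic}). For the Davis complex these statements are the main theorems of \cite{ER2} and \cite{ER1}.

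Holomorphic actions have no points of codimension 3, so for them the Hecke algebra is always free. This proves the conjecture of Etingof, Gan and Oblomkov \cite[Conjecture 3.4.1]{EGO} that generalized double affine Hecke algebras of higher rank are free. That conjecture is the wreath product version of the theorem on polygonal Fuchsian groups in \cite{ER1}; it was known in rank 1 \cite{EOR,ER1} and in type $\widetilde D_4$ \cite{Sa}. We also prove the conjecture of Malle and Rouquier \cite{MR} that the Hecke algebra of a complex reflection group is free over its parabolic subalgebras. See \cite{CC} and \cite[\S2.3]{CCPP} for the cases known before. Along the way we get a proof of the Brou\'e--Malle--Rouquier freeness theorem which does not use the classification. That theorem had been established case by case (see \cite[\S2.2]{CCPP}), and we do not rely on it.

One would like algebraic flatness to hold whenever the topological condition of \cite{E} does. We show that this is false, even for an involution of a contractible complex manifold (Proposition \ref{counter}). So the curvature hypothesis cannot be replaced by contractibility.

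The spanning theorem is proved by curve shortening, together with an induction on dimension which passes through the unit sphere of a tangent space. Geodesics have been used before as generators of braid-like groups by Allcock and Basak \cite{AB}, and as generators of Floer and Morse models of Hecke algebras by Honda, Krutowski, Tian and Yuan \cite{HTY,HKTY1}. The latter authors treat orbifolds with formal parameters in \cite{HKTY2}. Our proof of linear independence adapts the sheaf-theoretic deformation argument of \cite{ER1,ER2}, including the idea from \cite{ER2} of starting at a twisted group algebra. When there are points of codimension 3, Theorem \ref{main} also uses the rank 3 computation of \cite{ER2}. None of the other results depends on that computation, except for the description of the Coxeter flatness locus.

\section{Definition of the algebras $H$, $H(a,b)$}

\subsection{Locally linear actions}
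Let $X$ be a geodesic metric space in which closed balls are compact. Let $G$ act on $X$ by isometries and properly, so that each compact set meets only finitely many of its translates. We write $G_p$ for the stabilizer of $p$. We do not yet assume that $X$ is CAT(0), because we will also need spheres.

Recall from \cite[Chapter II]{BH} that in a CAT(0) space two points $x,y$ are joined by a unique geodesic $[x,y]$, local geodesics are geodesics, and balls are convex and contractible. Also, if $c_\pm$ are constant speed geodesics issuing from one point, then $d(c_-(r),c_+(r))/r$ is nondecreasing in $r$.

\begin{definition}\label{ll}
The action is \emph{locally linear} if every $p\in X$ has a $G_p$-invariant open neighborhood isometric to a product $U\times C$, with the following properties. The space $U$ is a convex Riemannian ball with center $u$, the space $C$ is CAT(0), and $p\in\{u\}\times C$. The group $G_p$ acts trivially on $C$, and acts faithfully on $U$ by orientation preserving isometries.
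\end{definition}

All our actions will be locally linear. For example, a faithful, proper, orientation preserving isometric action on a complete oriented Riemannian manifold is locally linear, with $C$ a point.

Put $V_p=T_uU$, so that $G_p\subset SO(V_p)$. We identify $U$ with a ball in $V_p$ by the exponential map. We shrink $U$ and $C$ to small balls, so that $B=U\times C$ is disjoint from $gB$ for $g\notin G_p$, and call $B$ a \emph{chart} at $p$. Two facts will be used repeatedly.
\begin{enumerate}
\item[(a)] A local geodesic in $B$ which passes through $p$, or tends to $p$, at time $0$ has the form $s\mapsto(sv,c(s))$. Here $v\in V_p$, and $c$ is a constant speed geodesic in $C$.
\item[(b)] Within distance $\rho$ of $p$, lengths and distances agree with those of the product of the Euclidean space $V_p$ with $C$, up to a factor $1+o(1)$ as $\rho\to0$.
\end{enumerate}

A point is \emph{regular} if its stabilizer is trivial, and \emph{singular} otherwise. A superscript $\circ$ denotes the set of regular points. The set $V_p^\circ$ is the complement of finitely many subspaces of codimension at least 2. Hence $X^\circ$ is open, dense and path connected, and $X^\circ\to X^\circ/G$ is a covering.

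Let $N_p\subset V_p$ be the orthogonal complement of the $G_p$-invariants. It does not depend on the chart, since it consists of the vectors in the tangent cone at $p$ orthogonal to all $G_p$-fixed ones. We call $\dim N_p$ the \emph{codimension} of $p$. It is never 1. If it is 2, then $G_p$ is a cyclic rotation group. If it is 3, then $G_p$ is a dihedral, tetrahedral, octahedral or icosahedral subgroup of $SO(3)$.

\subsection{Hecke algebras}
A \emph{co-orientation} of a point $p$ of codimension 2 is an orientation of $N_p$. Let $\cY$ be the set of $G$-orbits of connected components of the space of co-oriented points. Reversing the co-orientation gives an involution $Y\mapsto\bar Y$ of $\cY$. For $p$ of type $Y$ put $m_Y=|G_p|$. A small positive arc of angle $2\pi/m_Y$ in $N_p$ defines a conjugacy class in $\pi_1(X^\circ/G)$, whose elements are the \emph{meridians} of type $Y$.

Let $k$ be a commutative ring. A \emph{system of parameters} over $k$ is a collection of monic polynomials $P_Y\in k[z]$ of degrees $m_Y$ such that
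\begin{equation}\label{recip}
P_Y(0)\in k^\times,\qquad P_Y(0)\,P_{\bar Y}(z)=z^{m_Y}P_Y(1/z).
\end{equation}
The coefficients of $z,\dots,z^{m_Y-1}$ are called the \emph{middle coefficients}. The \emph{Hecke algebra} $H$ is the quotient of $k[\pi_1(X^\circ/G)]$ by the relations
\[
P_Y(T)=0\quad\text{for all meridians $T$ of type $Y$, }Y\in\cY.
\]
Its modules are the local systems on $X^\circ/G$ whose monodromy satisfies these relations. We call them \emph{Hecke local systems}. If $X$ is simply connected and $P_Y=z^{m_Y}-1$, then $H=k[G]$.

It is convenient to allow two base points $a,b\in X^\circ$. Consider paths in $X^\circ$ from $a$ to the orbit $Gb$, or equivalently paths in $X^\circ/G$. Let $H(a,b)$ be the $k$-span of their homotopy classes, modulo the elements obtained by inserting some $P_Y(T)$ into a path. Then $H(a,a)=H$, and composition with a fixed path identifies $H(a,b)$ with $H$ as a one-sided module. Every class has a rectifiable representative. Let $F_L(a,b)\subset H(a,b)$ be the span of the paths of length less than $L$.

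A system of parameters restricts to one for the action of $G_p$ on a chart at $p$, or equivalently on $V_p$. We denote the resulting \emph{local Hecke algebra} by $H_p$. It maps to $H$. In codimension 0 and 2 it equals $k$ and $k[z]/(P_Y)$, respectively. In codimension 3 the space $V_p^\circ/G_p$ is homotopy equivalent to a sphere with three punctures, so for suitable $Y_1,Y_2,Y_3\in\cY$ we have
\begin{equation}\label{tri}
H_p=k\langle x_1,x_2,x_3\rangle/\bigl(x_1x_2x_3-1,\ P_{Y_1}(x_1),\ P_{Y_2}(x_2),\ P_{Y_3}(x_3)\bigr).
\end{equation}
This is the algebra $A_+$ of a finite Coxeter group of rank 3.

\subsection{Spanning sets for $H(a,b)$}
Let $\Gamma\subset SO(V)$ be a nontrivial finite group. Call a plane through $0$ \emph{regular} if all its nonzero vectors are regular. Call a pair $(a,b)$ in $V$ \emph{generic} if $a$ and $gb$ span a regular plane for every $g\in\Gamma$. If $F$ is the fixed space of an element $g\ne1$, then $F+\R v\ne V$ for every $v$. It follows that each $v\in V^\circ$ lies in a regular plane, and that generic pairs are dense.

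Now let $\sigma$ be a local geodesic in $X$ with regular endpoints. Near a time $t$, write $\sigma(t+s)=(sv,c(s))$ in a chart at $p=\sigma(t)$. If $v\in V_p^\circ$, then $\sigma(t+s)$ is regular for all small $s\neq0$. Otherwise $\sigma$ is singular on a whole neighborhood of $t$. Both alternatives are open conditions on $t$, so the first always holds. Thus $\sigma$ has finitely many singular times.

At each of them choose $w$ which spans a regular plane with $v$, and replace $sv$ by $sv+\varepsilon(r-|s|)w$ for $|s|\le r$, where $r,\varepsilon>0$ are small. We call this a \emph{bypass}. We obtain a path in $X^\circ$, whose class we denote by $T_\sigma$. This class does not depend on $r$ or $\varepsilon$, so it has representatives of length arbitrarily close to that of $\sigma$. It may depend on the vectors $w$, which can be chosen arbitrarily.

If $X$ is CAT(0) and $a,b\in X^\circ$, we put $T_g=T_{[a,gb]}\in H(a,b)$ for $g\in G$.

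\begin{theorem}\label{span}
Let $X$ be CAT(0). For every system of parameters and every $L$, the module $F_L(a,b)$ is spanned by the $T_g$ with $d(a,gb)<L$. In particular, the elements $T_g$, $g\in G$, span $H(a,b)$.
\end{theorem}

We first treat linear actions.

\begin{proposition}\label{lin}
Let $\Gamma\subset SO(V)$ be a nontrivial finite group and $(a,b)$ a generic pair. For every system of parameters, the segments $[a,gb]$, $g\in\Gamma$, span $H(a,b)$.
\end{proposition}

Both statements will follow from the next lemma, in which $X$ need not be CAT(0).

\begin{lemma}\label{short}
Suppose that Proposition \ref{lin} holds for $G_p\subset SO(V_p)$ at every singular point $p\in X$. Let $E\subsetneq H(a,b)$ be a $k$-submodule. Call a path \emph{bad} if its class is not in $E$, and let $L$ be the infimum of the lengths of bad paths. Then there is a local geodesic $\sigma$ of length $L$ from $a$ to $Gb$ such that $T_\sigma\notin E$, for any choice of bypasses.
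\end{lemma}

\begin{proof}
{\bf Step 1: local replacement.} Let $p$ be singular, and let $x,y$ be regular points within distance $\rho$ of $p$. We claim:
\begin{quote}
$(*)$ Any path from $x$ to $G_py$ in the regular part of the chart is a linear combination of paths $\lambda_g$, $g\in G_p$, where $\lambda_g$ goes from $x$ to $gy$ and has length at most $d(x,gy)+o(\rho)$.
\end{quote}
Here the error $o(\rho)$ is uniform in $x,y$. Indeed, $C$ is contractible, so the class of a path depends only on its $V_p$-component. Join the $V_p$-components of $x,y$ to a generic pair by arbitrarily short segments in $V_p^\circ$, and apply Proposition \ref{lin}. For the $C$-component take the geodesic, and run both components at constant speed. The bound on the length follows from (b).

We need a refinement when $x,y$ are the points $s=\mp r$ of a unit speed geodesic $(sv,c(s))$ with $v\in V_p^\circ$. Take the generic pair close to $(-rv+\varepsilon w,\,rv+\varepsilon w)$, with $\varepsilon$ very small. Then $\lambda_1$ is homotopic to the bypass defined by $w$. For $g\ne1$ we have $gv\ne v$, so $|v+gv|<2|v|$. Therefore, by (b):
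\begin{quote}
$(**)$ For small $r$, one can take $\lambda_1$ to be any prescribed bypass, and all $\lambda_g$ with $g\neq1$ to have length strictly less than $2r$.
\end{quote}

{\bf Step 2: a limit of bad paths.} If $L=0$, then sufficiently short bad paths are homotopic to the constant path, and we take $\sigma$ constant. So let $L>0$. Choose bad paths $\gamma_n$ of lengths $L_n\to L$, parametrized by $[0,L]$ with constant speed. By the Arzel\`a--Ascoli theorem, we may assume that they converge uniformly to a 1-Lipschitz path $\gamma$ in $X$. Since $Gb$ is discrete, we may also assume that they all have the same endpoints as $\gamma$.

Suppose that $\gamma(t)$ is regular and $t_1<t_2$ are close to $t$. For large $n$, replacing $\gamma_n|_{[t_1,t_2]}$ by a geodesic does not change the class of $\gamma_n$. So the new path has length at least $L$. In the limit we get $d(\gamma(t_1),\gamma(t_2))\ge t_2-t_1$. Thus $\gamma$ is a unit speed local geodesic wherever it is regular.

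Suppose that $p=\gamma(t)$ is singular. Apply $(*)$ to $\gamma_n|_{[t-r,t+r]}$, with $\rho=2r$ and $n$ large. This writes $\gamma_n$ as a linear combination of paths in which that piece is replaced by some $\lambda_g$, and the rest of $\gamma_n$ is translated by $g$. One of these paths is bad, and so has length at least $L$. Let $n\to\infty$ along a subsequence on which $g$ is constant. We find $g_r\in G_p$ with
\begin{equation}\label{key}
d\bigl(\gamma(t-r),\,g_r\gamma(t+r)\bigr)\ge 2r-o(r)\qquad(r\to0).
\end{equation}

{\bf Step 3: unfolding at a singular time.} Suppose that $p=\gamma(t)$ is singular and that $\gamma(t-r)$ is regular for all small $r>0$. We claim that $\gamma(t+r)$ is also regular for small $r>0$, and that for some $g\in G_p$ the path $\gamma|_{[0,t]}$ followed by $g\gamma|_{[t,L]}$ is a geodesic near $t$.

By Step 2 and (a), we have $\gamma(t-r)=(-rv,c_-(r))$. Here $v\in V_p^\circ$, and $c_-$ is a geodesic of speed $\kappa$, with $|v|^2+\kappa^2=1$. Write $g_r\gamma(t+r)=(y_r,z_r)$, and consider the vectors
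\[
\xi=(rv,\kappa r),\qquad \zeta=\bigl(y_r,\ d(c_-(0),z_r)\bigr)
\]
in $V_p\oplus\R$. We have $|\xi|=r$. We have $|\zeta|\le r$, since $\gamma$ is 1-Lipschitz. By \eqref{key}, (b) and the triangle inequality in $C$, we have $|\xi+\zeta|\ge2r-o(r)$. The parallelogram law gives $|\xi-\zeta|=o(r)$, so $y_r/r\to v$. As $V_p^\circ$ is an open cone, $\gamma(t+r)$ is regular for small $r>0$.

By Step 2 again, $\gamma(t+r)=(rv',c_+(r))$ is a unit speed geodesic. Let $r\to0$ along a sequence on which $g_r$ is a constant $g$. Then $gv'=v$, so $c_+$ has speed $\kappa$, and \eqref{key} gives $d(c_-(r),c_+(r))/r\to2\kappa$ along this sequence. The ratio is nondecreasing in $r$ and at most $2\kappa$, so it equals $2\kappa$. Hence $c_-$ and $c_+$ together form a geodesic, which proves the claim.

{\bf Step 4: there are finitely many singular times.} The singular times of $\gamma$ form a compact subset of $(0,L)$. Suppose that it is infinite, and let $t^*$ be its least accumulation point. By Step 3, a singular time isolated from the left is isolated. So the singular times before $t^*$ form an increasing sequence with limit $t^*$.

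Applying Step 3 at each of them in turn, we obtain a local geodesic on $[0,t^*)$ with the same image in $X/G$ as $\gamma$ at every time. It converges at $t^*$, since $X$ is complete. By (a), applied at the limit point, it is either regular at all times just before $t^*$ or singular at all of them. This is a contradiction.

So $\gamma$ has finitely many singular times $t_1,\dots,t_q$. By Step 3, its projection to $X/G$ is also the projection of a unit speed local geodesic $\sigma:[0,L]\to X$ from $a$ to $Gb$.

{\bf Step 5: conclusion.} Fix a small $r>0$. Outside the intervals $(t_i-r,t_i+r)$, the path $\gamma$ lies in a compact subset of $X^\circ$. So for large $n$, the path $\gamma_n$ is homotopic in $X^\circ/G$ to one which follows $\sigma$ outside these intervals, and on the $i$-th interval stays in the regular part of the chart at $\sigma(t_i)$.

Expand each of these $q$ pieces by $(**)$. One term of the resulting sum is a multiple of $T_\sigma$. In every other term, at least one piece has length strictly less than $2r$. The remaining pieces are either shorter than $2r$ or are bypasses, which can be taken of length arbitrarily close to $2r$. So these terms are multiples of paths of length less than $L$, and they lie in $E$. Since $\gamma_n$ is bad, $T_\sigma\notin E$.
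\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
We use induction on $\dim V$. If $\dim V=2$, then $\Gamma$ is cyclic of some order $m$, and $H=k[T]/(P(T))$. The segments $[a,gb]$ turn about the origin through all the angles in $(-\pi,\pi)$ from one class modulo $2\pi/m$. So, up to a common invertible factor, they represent $1,T,\dots,T^{m-1}$. These elements span $H$. (Here it is essential that $P(0)$ is invertible.)

Let $\dim V\ge3$, and let $S\subset V$ be the unit sphere. Radial projection is an equivariant homotopy equivalence $V^\circ\to S^\circ$. It identifies the Hecke algebras, and takes the segments $[a,gb]$ to shortest arcs of great circles. So we may assume $a,b\in S$ and work on $S$. Since $\dim T_pS<\dim V$, the induction hypothesis allows us to apply Lemma \ref{short} to $S$.

Let $E$ be the span of the shortest arcs from $a$ to the points $gb$, and suppose that $E\ne H(a,b)$. The lemma gives a great circle arc $\sigma$ from $a$ to some $gb$, possibly winding several times, with $T_\sigma\notin E$. It lies in the regular plane spanned by $a$ and $gb$. So $\sigma$ is itself a bad path in $S^\circ$, of minimal length $L$, and $L\ne\pi$.

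If $L<\pi$, then $\sigma$ is a shortest arc and is not bad. If $L>\pi$, then $\sigma$ has a conjugate point in its interior, because $\dim S\ge2$. So there are shorter paths with the same endpoints arbitrarily close to $\sigma$. They are homotopic to $\sigma$ in $S^\circ$, hence bad, which contradicts minimality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{span}]
Let $E$ be the span of the $T_g$ with $d(a,gb)<L$. Then $E\subset F_L(a,b)$. If the inclusion were strict, Lemma \ref{short} would give a local geodesic $\sigma$ from $a$ to some $gb$, of length less than $L$, with $T_\sigma\notin E$ for every choice of bypasses. But $X$ is CAT(0), so $\sigma=[a,gb]$ and $T_g\in E$.
\end{proof}

\section{Flat systems of parameters}

From now on $X$ is CAT(0), except in \S\ref{sharp}.

\subsection{Definition of a flat system of parameters}

\begin{definition}
A system of parameters is \emph{flat} if the elements $T_g$, $g\in G$, form a basis of $H(a,b)$ over $k$.
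\end{definition}

We will often use the fact that $n$ generators of a free $k$-module of rank $n$ form a basis.

\begin{proposition}\label{indep}
Flatness does not depend on $a,b$ or on the bypasses. For flat parameters, $F_L(a,b)$ is free of rank $n_L(a,b)=\#\{g: d(a,gb)<L\}$, and $F_{L'}(a,b)/F_L(a,b)$ is free for $L'>L$.
\end{proposition}

\begin{proof}
The second statement is immediate from Theorem \ref{span}. By the same theorem, the $T_g$ with $d(a,gb)<L$ are independent if and only if $F_L(a,b)$ is free of rank $n_L(a,b)$. This condition does not involve the bypasses. Let $\Lambda(a,b)\in[0,\infty]$ be the supremum of the $L$ for which it holds.

Suppose that no distance $d(a,gb)$ lies in $[L-\varepsilon,L+\varepsilon]$. Join $a,b$ to nearby points $a',b'$ by paths in $X^\circ$ of total length less than $\varepsilon$. Under the resulting identification,
\[
F_{L-\varepsilon}(a,b)\subset F_L(a',b')\subset F_{L+\varepsilon}(a,b).
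\]
The outer terms are equal, and $n_L(a',b')=n_L(a,b)$. So the condition is locally constant in $(L,a,b)$ away from the sets $L=d(a,gb)$.

It follows that $\Lambda$ is continuous, and that where it is finite it equals one of the distances $d(a,gb)$. These form a locally finite family of functions which are 1-Lipschitz in $a$ and in $b$. So, as $a$ or $b$ moves along a rectifiable path in $X^\circ$, a finite value of $\Lambda$ changes by at most the length of the path, and remains finite. Thus $\Lambda$ is either finite everywhere or infinite everywhere.
\end{proof}

\subsection{When is a system of parameters flat?}
Here is our main result.

\begin{theorem}\label{main}
Let $G$ act properly and locally linearly on a proper CAT(0) space $X$. A system of parameters over a commutative ring $k$ is flat if and only if, for every point $p$ of codimension 3, the algebra \eqref{tri} is free of rank $|G_p|$ over $k$. In that case $H_p$ is free of rank $|G_p|$ and embeds in $H$, for every $p\in X$.
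\end{theorem}

The local condition is completely explicit. We need only the following feature of it.

\begin{theorem}[{\cite[Section 4]{ER2}}]\label{rank3}
For each of the dihedral, tetrahedral, octahedral and icosahedral groups, there is a system of equations over $\Z$ on the coefficients of $P_{Y_1},P_{Y_2},P_{Y_3}$ which holds in $k$ if and only if the algebra \eqref{tri} is free of rank $|G_p|$. One equation involves only the constant terms. The others are linear and homogeneous in the middle coefficients.
\end{theorem}

Before proving Theorem \ref{main}, we deduce the form it takes for generic parameters. Suppose that $Y\ne\bar Y$ for all $Y$. This holds for Coxeter groups and for holomorphic actions. Let $R$ be the ring of Laurent polynomials over $\Z$ in variables $t_{Yl}=t_{\bar Yl}^{-1}$, $1\le l\le m_Y$. The \emph{generic Hecke algebra} is defined over $R$ by $P_Y=\prod_l(z-t_{Yl})$.

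\begin{corollary}\label{generic}
If $X$ has no points of codimension 3, then the generic Hecke algebra is a free $R$-module with basis $T_g$, $g\in G$. Otherwise it is a nonzero torsion $R$-module.
\end{corollary}

\begin{proof}
The first statement is a special case of Theorem \ref{main}. For the second we use the determinant argument of \cite{ER1}. Let $p$ have codimension 3, and let $K$ be the fraction field of $R$. By Proposition \ref{lin}, the algebra $H_p\otimes K$ has finite dimension $D$. Take the determinant of $x_1x_2x_3=1$ in its regular representation. We find that a product of three monomials is 1, where the $i$-th has degree $D$ in the variables $t_{Y_il}$.

Some pair $\{Y,\bar Y\}$ occurs an odd number of times among $Y_1,Y_2,Y_3$. The degree of the product in the $t_{Yl}$ is then an odd multiple of $D$, so $D=0$. Thus $1=0$ in $H_p\otimes K$, and hence in $H\otimes K$. Finally, $H\neq0$ because it specializes to $\C[G]$.
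\end{proof}

\subsection{Proof of Theorem \ref{main}}
Suppose first that the parameters are flat, and let $p$ be singular. By Proposition \ref{indep}, we may take $a,b$ so close to $p$ that the paths $T_g$, $g\in G_p$, lie in a chart at $p$. Then the composition
\[
H_p(a,b)\longrightarrow H(a,b)\longrightarrow\bigoplus_{g\in G_p}kT_g
\]
is surjective, where the second map is the coordinate projection. By Proposition \ref{lin}, the source is generated by $|G_p|$ elements. So the composition is an isomorphism. This proves the ``only if'' part and the last assertion.

Now assume the condition in codimension 3. We must show that the $T_g$ are linearly independent.

\medskip
{\bf Reduction to nilpotent middle coefficients.}
Let $\widetilde R$ be the commutative ring generated by the coefficients of all the $P_Y$ and the inverses of their constant terms. The relations are \eqref{recip} and the equations of Theorem \ref{rank3} at all points of codimension 3. Our parameters are obtained from $\widetilde R$ by base change, so it suffices to treat $k=\widetilde R$.

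Give the constant terms degree 0 and the middle coefficients degree 1. All the relations are homogeneous, so $\widetilde R$ is graded. Hence the ideal $I$ generated by the middle coefficients satisfies $\bigcap_nI^n=0$, and it suffices to prove independence over each $\widetilde R/I^n$.

We may therefore assume that the middle coefficients lie in a nilpotent ideal $I\subset k$. Put $k_n=k/I^{n+1}$.

\medskip
{\bf Cohomology.}
Let $X'\subset X$ be the open set of points of codimension at most 3. For $p\in X'$, the algebra $H_p$ is free of rank $|G_p|$. Put $Q=X'/G$ and $Q^\circ=X^\circ/G$, and let $\pi:X'\to Q$ be the projection.

\begin{lemma}\label{coh}
For every abelian group $A$, we have $H^1(X',A)=H^2(X',A)=0$ and $H^2(Q,\pi_*A)=0$.
\end{lemma}

\begin{proof}
Let $j:X'\to X$ be the inclusion. In a chart $U\times C$, the set $X'$ is the product of $C$ with the complement in $U$ of finitely many subspaces of codimension at least 4. This product is 2-connected. So $j_*A=A$ and $R^1j_*A=R^2j_*A=0$. By the Leray spectral sequence, $H^i(X',A)=H^i(X,A)$ for $i\le2$, and $X$ is contractible.

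The preimage under $\pi$ of the image of a chart is a disjoint union of contractible open sets. So $R^i\pi_*A=0$ for $i>0$, and $H^2(Q,\pi_*A)=H^2(X',A)$.
\end{proof}

We will use the standard gluing principle for gerbes \cite[Chapter 5]{Br}. Suppose that the objects of a stack on a space $Z$ exist locally and are locally isomorphic, and that their automorphism sheaves are compatibly identified with an abelian sheaf $\mathcal A$. Then a global object exists if $H^2(Z,\mathcal A)=0$, and it is unique up to isomorphism if $H^1(Z,\mathcal A)=0$.

\medskip
{\bf The twisted regular representation.}
Over $k_0$ we have $P_Y=z^{m_Y}-\theta_Y$ with $\theta_Y\in k_0^\times$. For an open set $O\subset X'$, consider local systems of free rank one $k_0$-modules on $O^\circ$. Call one \emph{admissible} if its monodromy along a full turn around every co-oriented point of type $Y$ in $O$ is $\theta_Y$.

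Let $B$ be a chart at $p\in X'$. The group $\pi_1(B^\circ)$ is generated by conjugates of such full turns. A full turn is the $m_Y$-th power of a meridian, so its image in $H_p\otimes k_0$ is the scalar $\theta_Y$. This algebra is free of positive rank over $k_0$, so we get a character $\pi_1(B^\circ)\to k_0^\times$.

Thus admissible local systems exist on $B^\circ$, and any two are isomorphic. Since $B^\circ$ is connected, they form a gerbe on $X'$ with band $k_0^\times$. By Lemma \ref{coh}, there is an admissible local system $\cK$ on $X^\circ$, unique up to isomorphism. In particular, $g^*\cK\cong\cK$ for all $g\in G$.

Let $\cL_0=\pi_!\cK$ be the local system on $Q^\circ$ whose stalk at the image of $b$ is $\bigoplus_{g\in G}\cK_{gb}$. The $m_Y$-th power of a meridian of type $Y$ acts on it by $\theta_Y$, so it is a Hecke local system. Its restriction to $B^\circ/G_p$ is a direct sum, indexed by $G/G_p$, of cyclic $H_p\otimes k_0$-modules which are free of rank $|G_p|$ over $k_0$. Hence this restriction is a free $H_p\otimes k_0$-module.

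\medskip
{\bf Deformation.}
We construct by induction Hecke local systems $\cL_n$ on $Q^\circ$, with stalks free over $k_n$, such that $\cL_n$ reduces to $\cL_{n-1}$. Suppose that $\cL_{n-1}$ is given. For an open set $O\subset Q$, a \emph{lift} over $O$ is a local system of free $k_n$-modules on $O\cap Q^\circ$, satisfying the Hecke relations around the codimension 2 points of $O$, together with an isomorphism of its reduction with $\cL_{n-1}$.

Since $I$ is nilpotent, a map of free $k_n$-modules which is bijective modulo $I$ is bijective. It follows that on $B^\circ/G_p$ the system $\cL_{n-1}$ is a free module over $H_p\otimes k_{n-1}$. It also follows that any lift over $B/G_p$ is free over $H_p\otimes k_n$, with any lift of a basis as a basis. So lifts exist locally and are locally isomorphic.

Put $J=I^n/I^{n+1}$. The automorphisms of a lift are the maps $1+f$, where $f:\cL_0\to\cL_0\otimes_{k_0}J$ is a morphism of local systems on $O\cap Q^\circ$. By adjunction, such maps $f$ correspond to morphisms
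\[
\cK\longrightarrow\pi^*\cL_0\otimes J=\bigoplus_{g\in G}g^*\cK\otimes J\cong\cK\otimes\bigoplus_{g\in G}J
\]
on $\pi^{-1}(O)^\circ$. These are the locally constant functions on $\pi^{-1}(O)^\circ$ with values in $A=\bigoplus_{g}J$. They extend uniquely to $\pi^{-1}(O)$, because $B^\circ$ is connected and dense in every chart $B$. So the lifts form a gerbe with band $\pi_*A$, and Lemma \ref{coh} gives a global lift $\cL_n$.

\medskip
For large $n$ we have $k_n=k$, and we obtain a Hecke local system $\cL$ over $k$, with free stalks, which reduces to $\cL_0$. Choose a vector $e$ in its stalk at the image of $a$ which reduces to a generator of $\cK_a$. Transporting $e$ along $T_g$ gives a vector which reduces to a generator of $\cK_{gb}$. So these vectors form a basis modulo $I$, and hence a basis. Transport of $e$ is a $k$-linear map on $H(a,b)$, so the $T_g$ are linearly independent. This proves Theorem \ref{main}. \qed

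\subsection{Coxeter groups}
Let $W$ be a Coxeter group of finite rank and $\Sigma$ its Davis complex. The cells of $\Sigma$ are Euclidean Coxeter polytopes, indexed by the cosets of the finite standard parabolic subgroups, and its 1-skeleton is the Cayley graph. By Moussong's theorem, $\Sigma$ is a proper CAT(0) space \cite[Chapter 12]{D}.

A point $p$ in the interior of a cell has a neighborhood which is the product of a ball in that cell with a ball in the CAT(0) cone over the link of the cell. The stabilizer of $p$ in $W$ is generated by reflections whose normals are parallel to the cell. It therefore acts faithfully on the first factor and trivially on the second. So every subgroup of $W_+$ acts locally linearly on $\Sigma$, and Theorem \ref{main} applies to it.

Take $G=W_+$. A point is singular if and only if its stabilizer in $W$ has rank at least 2, and this rank is then its codimension. In the barycentric subdivision, the singular set is the full subcomplex on the centers of the cells of dimension at least 2. So $\Sigma^\circ$ retracts equivariantly onto the Cayley graph, and $\Sigma^\circ/W_+$ retracts onto the graph with two vertices joined by one edge for each $s_i$. Its fundamental group is generated by the loops $a_{ij}$ formed by pairs of edges, with relations $a_{ij}a_{ji}=a_{ij}a_{jl}a_{li}=1$.

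In $\Sigma/W_+$, the codimension 2 points of type $\{i,j\}$ form a set which is star-shaped about the center of the $2m_{ij}$-gon. Hence $\cY$ is the set of ordered pairs $(i,j)$ with $m_{ij}<\infty$, and the $a_{ij}$ are the meridians. So the generic Hecke algebra is $A_+(M)$.

Let $a=b$ be the identity vertex. The geodesic $[a,xa]$ meets each wall at most once, and a bypass crosses each wall through its singular point exactly once. So $T_x$ is given by a reduced word for $x$. Thus Corollary \ref{generic} specializes to the main theorem of \cite{ER1}, and Theorem \ref{main} specializes to \cite[Theorem 1.1]{ER2}.

\subsection{Flatness of generalized double affine Hecke algebras}
For a holomorphic action every point has even codimension, and the complex structure co-orients the points of codimension 2. So Corollary \ref{generic} gives the following result.

\begin{theorem}\label{hol}
Let $X$ be a simply connected complex manifold with a complete Riemannian metric of nonpositive curvature. Let $G$ act on $X$ faithfully and properly by holomorphic isometries. Then the generic Hecke algebra of $X/G$ is a free $R$-module, with basis $T_g$, $g\in G$.
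\end{theorem}

This covers, for example, all complex crystallographic groups and all discrete groups of automorphisms of bounded symmetric domains.

Let $d_1,\dots,d_m\ge2$ satisfy $\sum_j(1-1/d_j)\ge2$. The generalized double affine Hecke algebra $H_n$ of \cite[\S3.2]{EGO} is a quotient of the group algebra of the $n$-strand braid group of the sphere with $m$ punctures. The relations are
\[
\prod_{l=1}^{d_j}(U_j-u_{jl})=0,\qquad (T_i-t)(T_i+t^{-1})=0,
\]
where $U_j$ takes one point around the $j$-th puncture and the $T_i$ are the half twists. Let $\Gamma$ be the polygonal group of type $(d_1,\dots,d_m)$, acting on the Euclidean or hyperbolic plane $\mathbb H$.

\begin{corollary}[Conjecture 3.4.1 of \cite{EGO}]
The algebra $H_n$ is a free module over $\Z[u_{jl}^{\pm1},t^{\pm1}]$. It has a basis of braids indexed by $S_n\ltimes\Gamma^n$.
\end{corollary}

\begin{proof}
Take $X=\mathbb H^n$ and $G=S_n\ltimes\Gamma^n$. Then $X^\circ/G$ is the space of $n$ distinct unordered points on the sphere $\mathbb H/\Gamma$ with its $m$ cone points removed. The positive meridians are the conjugates of the $U_j$, of order $d_j$ in $G$, and of the $T_i$, of order 2 in $G$. So $H_n$ is obtained from the generic Hecke algebra by base change, and Theorem \ref{hol} applies.
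\end{proof}

\subsection{Hecke algebras of complex reflection groups}
Let $W\subset GL(V)$ be a finite complex reflection group. By Steinberg's theorem, $V^\circ$ is the complement of the reflecting hyperplanes. So the generic Hecke algebra $H$ of $V/W$ is the algebra of \cite{BMR}. The parabolic subgroups of $W$ are the stabilizers $W_p$, and the parabolic Hecke subalgebras are the local algebras $H_p$. Theorem \ref{hol} recovers the fact that $H$ is free of rank $|W|$, with a basis of straight segments. This basis gives more.

\begin{corollary}[The Malle--Rouquier conjecture \cite{MR}]
For every parabolic subgroup $W_p$, the algebra $H$ is free of rank $|W|/|W_p|$, both as a left and as a right $H_p$-module.
\end{corollary}

\begin{proof}
Choose $a$ outside all the proper real subspaces $F+\R gp$, where $F$ is a reflecting hyperplane and $g\in W$. Then the half-open segments $[a,gp)$ lie in $V^\circ$. Let $B$ be a chart at $p$, and take $b\in B^\circ$ very close to $p$.

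The path $T_g$ is then homotopic to a fixed initial part of $[a,gp)$ ending in $gB$, followed by a path in $gB^\circ$. The first part depends only on the coset $gW_p$. So $H(a,b)\cong H$ is generated by $|W|/|W_p|$ elements over $H_p$, acting at the endpoint $b$. We get a surjection $H_p^{\oplus|W|/|W_p|}\to H$ of free $R$-modules of rank $|W|$, which must be an isomorphism. The same argument for $H(b,a)$ treats the other side.
\end{proof}

\subsection{The curvature hypothesis}\label{sharp}
By \cite{E}, the Hecke algebra of a finite group acting on a contractible complex manifold is formally flat. It need not be algebraically flat.

\begin{proposition}\label{counter}
There is a contractible complex manifold $X$ with a holomorphic action of $G=\Z/2$ whose generic Hecke algebra is not free over $R=\Z[t_1^{\pm1},t_2^{\pm1}]$, nor after tensoring with $\C$.
\end{proposition}

\begin{proof}
Let $\Pi=\langle\mu,x\mid\mu^2x\mu^{-2}=x^2\rangle$. Let $Z$ be its presentation complex with an extra disk attached along $\mu$, and let $z_0$ be the center of this disk. Embed $Z$ piecewise linearly in $\C^3$ so that near $z_0$ it coincides with a complex line. Take an open regular neighborhood $\Omega$ of $Z$ which near $z_0$ is the product of a disk in this line with a transversal complex ball $D$ through $z_0$. Then $D$ is a smooth closed divisor in $\Omega$. The complement $\Omega\setminus D\simeq Z\setminus\{z_0\}$ has fundamental group $\Pi$, with meridian $\mu$.

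Let $X\to\Omega$ be the double cover branched along $D$ defined by $\mu\mapsto-1$, $x\mapsto1$. It is a complex manifold, homotopy equivalent to the corresponding branched cover $\widetilde Z$ of $Z$. The relation $\mu^2=1$ forces $x=1$, so $\Pi/\langle\!\langle\mu^2\rangle\!\rangle=\Z/2$ and $\widetilde Z$ is simply connected. Also $\chi(\widetilde Z)=2\chi(Z)-1=1$. A simply connected finite 2-complex of Euler characteristic 1 is contractible, so $X$ is contractible.

The Hecke algebra is $R[\Pi]/\bigl((\mu-t_1)(\mu-t_2)\bigr)$. Its complex fiber at $(t_1,t_2)=(1,-1)$ is $\C[\Z/2]$, which has dimension 2. Its fiber at $(\sqrt2,1)$ maps onto the 3-dimensional algebra of upper triangular matrices, by
\[
\mu\mapsto\begin{pmatrix}\sqrt2&0\\0&1\end{pmatrix},\qquad
x\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix}.
\]
All fibers of a free module have the same dimension, so the Hecke algebra is not free.
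\end{proof}

\end{document}
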